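\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\sha}{{\mbox{\textcyr{Sh}}}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\theoremstyle{remark}
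\newtheorem{Rem}[Lem]{Remark}
\newtheorem{Not}[Lem]{Notation}

\begin{document}

\title[Tate-Shafarevich groups without isogenies]{Large Tate-Shafarevich groups of elliptic curves with surjective Galois representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 11G05; Secondary 11G18, 11R45}
\keywords{Tate-Shafarevich group, elliptic curve, quadratic twist, congruent curves}

\begin{abstract}
We show that the $5$-torsion of the Tate-Shafarevich group is unbounded among elliptic curves over $\Q$ which have rank zero, no rational isogeny and surjective mod $5$ representation. We also construct, for every odd $n>1$, an elliptic curve over a totally real field with surjective mod $n$ representation, a positive proportion of whose quadratic twists have an element of order $n$ in their Tate-Shafarevich group. For a prime $n=p$ the proportion is at least $1/(p+1)$ in a family of twists given by finitely many local conditions; the conjectural value is $1/p+O(1/p^3)$. For $p=3$ and $p=5$ we obtain positive upper density over $\Q$, for almost every curve with a given mod $p$ representation.
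\end{abstract}

\maketitle

\section{Introduction}
Notation, including the ordering of quadratic twists, is fixed in Section~\ref{Selm}.

For an odd prime $p$, the known constructions of large groups $\sha(E/K)[p]$ use an isogeny of degree $p$ or a field extension of degree divisible by $p$. Kloosterman \cite{Kl} used isogenies to show that $\sha(E/K)[p]$ is unbounded over fields of degree $O(p^4)$, and asked for large $p$-Selmer groups with $p>3$ and $E[p]$ irreducible. We give two constructions that use neither isogenies nor such extensions. The first one works over $\Q$.

\begin{Thm}\label{MainThm}
Let $E_0/\Q$ be an elliptic curve and let $k\in\Z_{>0}$. There are elliptic curves $E/\Q$, with infinitely many distinct $j$-invariants, such that $E[5]$ is a quadratic twist of $E_0[5]$, the group $E(\Q)$ is finite, and
\[ \dim_{\F_5}\sha(E/\Q)[5]\geq k. \]
\end{Thm}

\begin{Cor}\label{MainCor}
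The dimension of $\sha(E/\Q)[5]$ is unbounded among elliptic curves $E/\Q$ of rank zero which have no rational isogeny of prime degree and satisfy $\Gal(\Q(E[5])/\Q)=\GL_2(\F_5)$.
\end{Cor}

The second construction works at all odd primes. Bhargava, Klagsbrun, Lemke Oliver and Shnidman \cite[Conjecture 1.1]{BKLS} conjecture that for every $E/K$ and every $n\geq2$, a positive proportion of the quadratic twists of $E$ have an element of order $n$ in $\sha$. We prove cases of this in which $E[n]$ has the largest possible Galois group.

\begin{Thm}\label{ThmAll}
Let $n>1$ be odd. There are a totally real field $K$ and an elliptic curve $E/K$ with $\Gal(K(E[n])/K)=\GL_2(\Z/n\Z)$ such that the set
\[ \{\chi \mid E^\chi(K) \mbox{ is finite and } \sha(E^\chi/K) \mbox{ has an element of order } n\} \]
of quadratic characters of $K$ has positive lower density. If $n=p$ is prime, then it has lower density at least $1/(p+1)$ inside a family defined by finitely many local conditions.
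\end{Thm}

Delaunay's heuristics \cite{De} predict that $p$ divides $\#\sha$ for a proportion
\[ 1-\prod_{i\geq1}(1-p^{1-2i})=\frac1p+O\Big(\frac1{p^3}\Big) \]
of the curves of rank zero. Almost all twists in our family have rank zero, so the bound $1/(p+1)$ should be asymptotically sharp.

For $p\in\{3,5\}$ the curves with the same $p$-torsion and Weil pairing as $E_0$ form a family $E_t$, parametrized by the non-cuspidal points $t\in\Ps^1(\Q)$ (see \cite{RS}). Here no extension of $\Q$ is needed.

\begin{Thm}\label{ThmQ}
Let $p\in\{3,5\}$ and let $E_0/\Q$ be any elliptic curve. For all $t\in\Ps^1(\Q)$ outside a set of density zero (ordering by height), the squarefree integers $d$ with $E_t^d(\Q)$ finite and $\sha(E_t^d/\Q)[p]\neq0$ have positive upper density.
\end{Thm}

It is known that $\sha(E/\Q)[p]$ is unbounded for $p\in\{2,3,5,7,13\}$ (see \cite{Ca}, \cite{Kr}, \cite{Fi}, \cite{Ma1}); the curves in these papers have a rational $p$-isogeny. Clark and Sharif \cite{CS} and Matsuno \cite{Ma2} allow $E[p]$ to be irreducible, but their classes appear only after an extension of degree $p$. For odd $n$, the cases of the above conjecture proved in \cite{BKLS} and \cite{SW} also rest on isogenies. Congruent curves have been used before to make elements of $\sha$ visible (see \cite{CM}, \cite{Sh}). That method needs rational points on the second curve, whereas all the curves we compare in Theorems~\ref{ThmAll} and \ref{ThmQ} have rank zero.

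We regard a Selmer group as an intersection of two Lagrangian subgroups, as in \cite{PR}. Let $v$ be a place of multiplicative reduction at which $E[p]$ is rational. The local condition of $E$ at $v$ is then determined by one of the $p+1$ lines in $E[p]$, and the $p+1$ possible conditions together contain every isotropic vector. So if $p+1$ congruent curves have distinct lines at $v$ and the same conditions elsewhere, one of them has a non-zero Selmer group. This remains true in a family of twists, where Smith's theorems \cite{Sm1}, \cite{Sm2} control the rank. We do not know which of the curves carries the class. In Theorem~\ref{ThmAll} this does not matter, because we take the curves to be Galois conjugates of each other.

For Theorem~\ref{MainThm} we raise the $5$-Selmer rank one prime at a time, as in \cite{GP}, \cite{LL} and \cite{MR2}, and realize the new local conditions on a curve $E_t$. As in \cite{Ma1}, we bound the rank by a $2$-descent on a twist $E_t^d$; for this we use a Markov chain of the kind introduced in \cite{SD} and \cite{KMR}. The difficulty is that the two steps are circular. The primes which raise the $5$-Selmer rank depend on $d$, while the $d$ which kill the $2$-Selmer group depend on $t$. We therefore choose both at random and independently, with $d$ much larger than $t$, and apply the Chebotarev theorem of Lemke Oliver and Smith \cite{LS} in both directions.

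\begin{Rem}
We do not settle whether $\sha(E/\Q)[p]$ is unbounded for $p=11$ or for any $p\geq17$. Our method needs many curves with the same $p$-torsion, and for $p\geq7$ a fixed number field has only finitely many. For the same reason the field in Theorem~\ref{ThmAll} depends on $n$.
\end{Rem}

Section~\ref{Selm} compares the Selmer groups of congruent curves. In Section~\ref{modular} we find such curves on twists of $X(N)$, and prove Theorems~\ref{ThmAll} and \ref{ThmQ}. Section~\ref{twists} contains the proofs of Theorem~\ref{MainThm} and its corollary.

\section{Selmer groups}\label{Selm}

Let $E$ be an elliptic curve over a number field $K$ and let $N\geq2$.

\begin{Def}
The \emph{Kummer image} of $E$ at a place $v$ is the kernel of $H^1(K_v,E[N])\to H^1(K_v,E)$. The Selmer group $S^N(E/K)$ consists of the classes in $H^1(K,E[N])$ which lie in the Kummer image at every place. The group $\sha(E/K)$ is the kernel of $H^1(K,E)\to\prod_vH^1(K_v,E)$.
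\end{Def}

If $E(K)$ is finite of order prime to $N$, then $S^N(E/K)\cong\sha(E/K)[N]$.

\begin{Not}
We write $E^\chi$ for the twist of $E$ by a quadratic character $\chi$ of $K$, and $E^d$ if $\chi$ belongs to $K(\sqrt d)$. Characters are ordered by the norm of the product of their ramified primes, and ``almost all'' means all but a set of density zero. A \emph{family} is a non-empty set of characters defined by conditions on the local components $\chi_v$ at finitely many places. Any finite collection of local components occurs, and every family has a positive density \cite{Wo}.
\end{Not}

The Weil pairing induces a perfect symmetric pairing on $H^1(K_v,E[N])$. A subgroup is \emph{Lagrangian} if it is its own orthogonal complement. The Kummer image is Lagrangian, and at a finite place $v\nmid N$ of good reduction it is the unramified subgroup $H^1_{ur}$. A \emph{Selmer structure} $\cL$ is a collection of Lagrangians $\cL_v$, equal to the Kummer image for all but finitely many $v$. We write $S(\cL)$ for the group of global classes which lie in every $\cL_v$.

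Fix a place $v$. Let $S^{rel}$ and $S^{str}$ be the groups obtained from $S(\cL)$ by replacing $\cL_v$ with $H^1(K_v,E[N])$ and with $0$. Poitou-Tate duality \cite[Theorem 2.3.4]{MR1} says that
\begin{equation}\label{PT}
W:=S^{rel}/S^{str}\subset H^1(K_v,E[N]) \quad\mbox{is Lagrangian.}
\end{equation}

\begin{Lem}\label{LemChange}
Let $N=p$ be prime and let $\cL$, $\cL'$ be Selmer structures which agree away from $v$. Put $h=\dim\cL_v/(\cL_v\cap\cL'_v)$.
\begin{enumerate}
\item If $p$ is odd, then $\dim S(\cL')-\dim S(\cL)$ has absolute value at most $h$ and is congruent to $h$ modulo $2$.
\item If $\cL_v\cap\cL_v'=0$ and the image of $S(\cL)$ in $\cL_v$ has dimension at least $e$, then
\[ \dim S(\cL')\leq\dim S(\cL)+h-2e. \]
\end{enumerate}
\end{Lem}

\begin{proof}
The difference of the dimensions is $\dim(W\cap\cL'_v)-\dim(W\cap\cL_v)$, which gives the bound in (1). For odd $p$ the Lagrangians of a quadratic space fall into two classes, and two of them are in the same class exactly when their intersection has even codimension in each. This gives the congruence. In (2), the space $W$ has dimension $h$ and its subspaces $W\cap\cL_v$ and $W\cap\cL'_v$ meet trivially. The first has dimension at least $e$, so the second has dimension at most $h-e$.
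\end{proof}

From now on in this section $N$ is odd and $M=E[N]$. Then $H^1(K_v,M)=0$ at the infinite places.

\begin{Lem}\label{LemRam}
Let $v\nmid N$ be a finite place at which $M$ is unramified and $\chi$ is ramified. Then $H^i(K_v,E^\chi[N])=0$ for $i=0,1$.
\end{Lem}

\begin{proof}
An element of the inertia group acts as $-1$, so $H^0=0$. Local duality gives $H^2=0$, and the Euler characteristic formula gives $H^1=0$.
\end{proof}

Let $v\nmid N$ be a finite place whose decomposition group $G_v$ acts trivially on $M$. Then $\mu_N\subset K_v$, so $G_v^{ab}/N\cong(\Z/N\Z)^2$, and $H^1(K_v,M)=\Hom(G_v,M)$ is a group of $2\times2$ matrices. The cup product on $H^1(K_v,\Z/N\Z)$ and the Weil pairing are both perfect and alternating. Hence the pairing of $\xi$ with itself is a unit times $\det\xi$. A \emph{line} is a cyclic subgroup $L\subset M$ of order $N$. It defines a Lagrangian
\[ \Lambda_L=\Hom(G_v,L). \]
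If $N$ is prime, then
\begin{equation}\label{lines}
\dim\Lambda_L=2,\qquad \dim(\Lambda_L\cap H^1_{ur})=1,\qquad \Lambda_L\cap\Lambda_{L'}=0\quad(L\neq L').
\end{equation}

\begin{Lem}\label{LemTate}
If $E$ has multiplicative reduction at such a place $v$, then its Kummer image is $\Lambda_L$ for a line $L$, which we call the \emph{Tate line} of $E$.
\end{Lem}

\begin{proof}
The reduction is split, since otherwise Frobenius would act as $-1$ on a quotient of $M$. So $E(K_v)=K_v^*/q^\Z$. The Kummer class of $z\in K_v^*$ is $g\mapsto g(z^{1/N})/z^{1/N}$, and these classes make up $\Lambda_L$ for $L=\mu_N$.
\end{proof}

\begin{Not}\label{NotN}
For an odd integer $n=\prod p^{\nu_p}>1$ put $N=\prod p^{2\nu_p-1}$, the product being over the primes dividing $n$. Let $m=\#\Ps^1(\Z/N\Z)$ be the number of lines. If $n=p$, then $N=p$ and $m=p+1$.
\end{Not}

\begin{Prop}\label{PropPigeon}
Let $E_1,\dots,E_m$ be elliptic curves over $K$ whose $N$-torsion is identified with one Galois module $M$, compatibly with the Weil pairings. Suppose that $H^0(K,M)=0$ and that $v\nmid N$ is a finite place such that
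\begin{itemize}
\item the $E_i$ have the same Kummer image at every place other than $v$;
\item $G_v$ acts trivially on $M$, all $E_i$ have multiplicative reduction at $v$, and their Tate lines are distinct.
\end{itemize}
Then some $S^N(E_i/K)$ has an element of order $n$. Moreover, for $p\mid n$ the parity of $\dim S^p(E_i/K)$ does not depend on $i$.
\end{Prop}

\begin{proof}
Fix $p\mid n$ and put $\nu=\nu_p$, $a=2\nu-1$. Let $S^{rel}_b$ and $S^{str}_b$ be the relaxed and strict groups at $v$ attached to $S^{p^b}(E_1/K)$. By (\ref{PT}) we have $\#S^{rel}_b=p^{2b}\#S^{str}_b$. Since $H^0(K,M)=0$, the natural map identifies $H^1(K,E_1[p^{a-1}])$ with the $p^{a-1}$-torsion of $H^1(K,E_1[p^a])$. It sends $S^{str}_{a-1}$ into $S^{str}_a$, and $S^{rel}_{a-1}$ onto $S^{rel}_a[p^{a-1}]$. Comparing orders, we see that $S^{rel}_a$ has an element $\xi$ of order $p^a$.

By (\ref{PT}) the localization $\xi_v$ is isotropic, so $\det\xi_v=0$ in $\Z/p^a\Z$. In suitable bases $\xi_v$ is diagonal with entries $p^b$ and $p^c$, where $b\leq c\leq a$. Then $b+c\geq a$, so $c\geq\nu$. Hence $p^{\nu-1}\xi$ has order $p^\nu$, and its localization takes values in a cyclic direct summand of $M[p^a]$.

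Adding these classes over all $p\mid n$, we get a class of order $n$ which satisfies the common Kummer conditions away from $v$ and lies in some $\Lambda_L$ at $v$. The line $L$ is the Tate line of some $E_i$, and the class belongs to $S^N(E_i/K)$.

The Kummer image at level $p$ is the preimage of the one at level $N$. So the last statement follows from Lemma~\ref{LemChange}(1), with $h\in\{0,2\}$ by (\ref{lines}).
\end{proof}

\section{Modular curves}\label{modular}

We shall use the following three results.

\begin{Thm}[{Smith, \cite[Theorem 2.14, Example 3.3]{Sm1} and \cite[Theorem 1.1]{Sm2}}]\label{Smith}
Let $E/K$ be an elliptic curve. Suppose that $\Gal(K(E[2])/K)\cong S_3$ or that $K=\Q$. Then the $2^\infty$-Selmer group of $E^\chi$ has corank at most $1$ for almost all $\chi$.
\end{Thm}

\begin{Thm}[{\cite[Theorem 2.4]{DD}}]\label{Parity}
Let $E$ be an elliptic curve with non-integral $j$-invariant over a totally real field, and let $p$ be any prime. The $p^\infty$-Selmer group of $E$ has even corank if and only if $E$ has root number $1$.
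\end{Thm}

\begin{Thm}[{\cite[Th\'eor\`eme 1.3]{MB}}]\label{MoretBailly}
Let $Y$ be a smooth geometrically connected curve over a number field $K_0$. For finitely many places $u$ let $\Omega_u\subset Y(K_{0,u})$ be open and non-empty. Then there are a finite extension $K_1/K_0$ in which these places split completely, and a point $P\in Y(K_1)$ which every $K_0$-embedding $K_1\to K_{0,u}$ maps into $\Omega_u$.
\end{Thm}

\begin{Not}
Let $n,N,m$ be as in Notation~\ref{NotN}. Fix an elliptic curve $E_0/\Q$, and put $M=E_0[N]$ and $F=\Q(M)$. Let $\cB$ be a finite set of primes containing the divisors of $2N$ and the bad primes of $E_0$. Let $Y_M/\Q$ be the curve classifying elliptic curves $E$ together with an isomorphism $E[N]\cong M$ that respects the Weil pairings. It is smooth and geometrically connected, it carries a universal curve, and $E_0$ defines a point $P_0\in Y_M(\Q)$.
\end{Not}

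\begin{Lem}\label{LemConst}
Let $\ell$ be a prime. The Kummer image in $H^1(\Q_\ell,M)$, and the isomorphism class of the Galois module $E[2]$, are locally constant on $Y_M(\Q_\ell)$.
\end{Lem}

\begin{proof}
A class $\xi\in H^1(\Q_\ell,M)$ defines a torsor under the universal curve. Its fibre at $P$ has a $\Q_\ell$-point exactly when $\xi$ lies in the Kummer image at $P$. The torsor is smooth over $Y_M$, so this is an open condition on $P$. Since $H^1(\Q_\ell,M)$ is finite and all Kummer images have the same order, the first claim follows. The second holds because the universal $2$-torsion is finite \'etale over $Y_M$.
\end{proof}

\begin{Prop}\label{PropFamily}
Let $K$ be totally real, and let $E_1,\dots,E_m$ come from points of $Y_M(K)$ and satisfy the hypothesis of Theorem~\ref{Smith}. Suppose that they have the same Kummer image at each place above $\cB$. Let $v$ be a finite place, not above $\cB$, at which $G_v$ acts trivially on $M$ and the $E_i$ have multiplicative reduction with distinct Tate lines. Let $\cT$ be the set of the other finite places, not above $\cB$, where some $E_i$ has bad reduction.

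Then there is a family $\cD$ of characters, trivial at $v$ and ramified at all places of $\cT$, with the following property. For almost all $\chi\in\cD$ every $E_i^\chi(K)$ is finite, and some $\sha(E_i^\chi/K)$ has an element of order $n$.
\end{Prop}

\begin{proof}
Prescribe $\chi_u$ to be trivial at $v$ and above $\cB$, and to be a fixed ramified character at each $u\in\cT$. At every remaining finite place the local root number $\varepsilon_u(E_1^\chi)$ equals $\chi_u(-1)$. By the product formula the global root number of $E_1^\chi$ is therefore $\prod\varepsilon_u(E_1^\chi)\chi_u(-1)$, where $u$ runs over the prescribed places and the real places. At a real place $\varepsilon_u=-1$. So we can prescribe $\chi_u$ at the real places in such a way that $E_1^\chi$ has root number $1$. This defines $\cD$.

Let $\chi\in\cD$. The curves $E_i^\chi$ have the same Kummer image at each finite place $u\neq v$. Above $\cB$ this is our assumption. At the other places where $\chi$ ramifies it follows from Lemma~\ref{LemRam}, and everywhere else all $E_i^\chi$ have good reduction. Lemma~\ref{LemRam} also shows that $E_1^\chi(K)[N]=0$ for all but finitely many $\chi$. So Proposition~\ref{PropPigeon} applies to the $E_i^\chi$.

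Take $p\mid n$. There is no rational $p$-torsion and the Cassels pairing is alternating, so $\dim S^p(E_i^\chi/K)$ has the parity of the $p^\infty$-Selmer corank. This parity is independent of $i$. By Theorem~\ref{Parity}, all $E_i^\chi$ have root number $1$, and hence even $2^\infty$-Selmer corank. By Theorem~\ref{Smith} these coranks vanish for almost all $\chi\in\cD$. In that case $E_i^\chi(K)$ is finite and $S^N(E_i^\chi/K)\cong\sha(E_i^\chi/K)[N]$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmAll}]
By Hilbert's irreducibility theorem we can choose $E_0$ with surjective mod $2N$ representation. Enlarge $\cB$ so that every conjugacy class of $\Gal(\Q(E_0[2N])/\Q)$ is the Frobenius class of an unramified prime in $\cB$. Let $\ell\notin\cB$ split completely in $F$. Let $K_0$ be a totally real field of degree $m$ in which $\ell$ and the primes of $\cB$ split completely, and label its places above $\ell$ by the lines of $M$. We apply Theorem~\ref{MoretBailly} to $Y_M$ with the following sets.
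\begin{itemize}
\item For $u$ above $\cB$, let $\Omega_u$ consist of the points with the same Kummer image and the same $2$-torsion module as $P_0$.
\item For $u$ above $\ell$ with label $L$, let $\Omega_u$ consist of the points with multiplicative reduction and Tate line $L$. It contains the Tate curve with parameter $\ell^N$, with a suitable level structure.
\item For $u$ real, let $\Omega_u=Y_M(\mathbf{R})$.
\end{itemize}
These sets are open by Lemma~\ref{LemConst}. Let $E/K_1$ be the resulting curve and let $K$ be the Galois closure of $K_1$ over $\Q$. Then $K$ is totally real, and $\ell$ and the primes of $\cB$ split completely in it. By the choice of $\cB$ we have $K\cap F=\Q$, so the mod $n$ representation of $E/K$ is surjective. Likewise $\Gal(K(E[2])/K)$ has elements of orders $2$ and $3$, so it is $S_3$.

Fix a place $v$ of $K$ above $\ell$. Every embedding $K\to\Q_\ell$ is obtained from $v$ by composing with an element of $\Gal(K/\Q)$. Hence there are $\sigma_1,\dots,\sigma_m\in\Gal(K/\Q)$ such that the conjugates $E_i=\sigma_iE$ have distinct Tate lines at $v$. They come from points of $Y_M(K)$, because $Y_M$ is defined over $\Q$. At each place above $\cB$ they have the Kummer image of $E_0$. Let $\cD$ be the family given by Proposition~\ref{PropFamily}.

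Let $\mathcal{G}$ be the set of characters in the statement of the theorem. The corresponding set for $E_i$ is $\sigma_i\mathcal{G}$, and these $m$ sets cover almost all of $\cD$. The ordering of characters is Galois invariant. Counting characters up to a bound which tends to infinity, we find
\[ (1-o(1))\,\#\cD\leq\sum_i\#(\cD\cap\sigma_i\mathcal{G})=\sum_i\#(\sigma_i^{-1}\cD\cap\mathcal{G}). \]
All places above $\ell$ other than $v$ lie in $\cT$. So a character in $\sigma_i^{-1}\cD$ is unramified at exactly one place above $\ell$, namely $\sigma_i^{-1}v$, and the sets $\sigma_i^{-1}\cD$ are disjoint. Thus $\mathcal{G}$ has lower density at least $1/m$ in the family $\bigcup_i\sigma_i^{-1}\cD$.
\end{proof}

Now let $n=p\in\{3,5\}$. The compactification $X_M$ of $Y_M$ has genus zero and a rational point. Choose a coordinate $t$ on $X_M$ in which the cusps are the roots of a monic polynomial $f\in\Z[t]$ of degree $(p^2-1)/2$. Over $F$ the curve $X_M$ is a component of $X(p)$. The integral model of $X(p)$, and its description near the cusps by the Tate curve \cite[VII.2]{DR}, show that after enlarging $\cB$ the following holds for all $\ell\notin\cB$.
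\begin{itemize}
\item The polynomial $f$ is separable modulo $\ell$. If $t$ does not reduce to a root of $f$, then $E_t$ has good reduction, which depends only on $t\bmod\ell$.
\item If $t$ reduces to a root of $f$, then $E_t$ has multiplicative reduction, and its minimal discriminant has valuation $p\,v_\ell(f(t))$.
\item If $\ell$ splits completely in $F$, then $f$ splits modulo $\ell$. The Tate line of $E_t$ depends only on the root to which $t$ reduces, and every line occurs.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{ThmQ}]
Call $t$ \emph{exceptional} if the set of $d$ in the theorem has density zero. Sort the exceptional $t$ according to the Kummer images of $E_t$ at the primes of $\cB$. This gives finitely many classes; let $\mathcal{E}$ be one of them.

Let $\ell\notin\cB$ split completely in $F$. If $\mathcal{E}\to\Ps^1(\F_\ell)$ were surjective, then $\mathcal{E}$ would contain $p+1$ points with distinct Tate lines at $\ell$. By Proposition~\ref{PropFamily}, one of them would not be exceptional. So $\mathcal{E}$ misses a point of $\Ps^1(\F_\ell)$ for each such $\ell$. Rational points are equidistributed in any finite product of the sets $\Ps^1(\F_\ell)$. The upper density of $\mathcal{E}$ is therefore at most $\prod_\ell(1-1/(\ell+1))=0$.
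\end{proof}

For the rest of the paper $p=5$, and $\cB$ contains all primes below $25$. We construct the curves needed for Theorem~\ref{MainThm}.

\begin{Lem}\label{LemIsog}
Only finitely many $E_t$ with $t\in\Ps^1(\Q)$ have a rational isogeny of prime degree $\ell\neq5$.
\end{Lem}

\begin{proof}
By \cite{Maz} we have $\ell\leq163$. Adding a subgroup of order $\ell$ to the moduli problem gives a geometrically connected cover of $X_M$ of degree $\ell+1$. It is ramified only above the $12$ cusps, with indices $1$ and $\ell$. So it has genus $5\ell-6\geq2$, and Faltings' theorem applies.
\end{proof}

In particular there is a $t_0\in\Z$ such that $E_{t_0}$ has no rational point of order $2$. Fix a prime $u_0\notin\cB$ of good reduction whose Frobenius has order $3$ on $E_{t_0}[2]$. For a real number $x$, let $\cP$ be the set of primes in $(\sqrt x,x]$ which split completely in $F$. For each $\ell\in\cP$ fix a line $L_\ell\subset M$.

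\begin{Lem}\label{LemCurves}
There is an absolute constant $R$ with the following property. Let $\kappa\geq1$, and let $u_1,\dots,u_J\notin\cB\cup\{u_0\}$ be distinct primes which split completely in $F$. If $x$ is large enough, then for every $\Sigma\subset\cP$ with $\#\Sigma\leq\kappa$ there are integers $t_1,\dots,t_J$ with $0<|f(t_j)|\leq x^{25(2\kappa+1)}$ such that the curves $E_j=E_{t_j}$ satisfy:
\begin{enumerate}
\item At the primes of $\Sigma\cup\{u_j\}$ the curve $E_j$ has multiplicative reduction, with discriminant of valuation $5$. Its Tate line at $\ell\in\Sigma$ is $L_\ell$.
\item The set $\cR_j$ of bad primes of $E_j$ outside $\cB\cup\Sigma\cup\{u_j\}$ has at most $R$ elements and contains no $u_i$. The sets $\cR_j$ are pairwise disjoint.
\item $\Gal(\Q(E_j[2])/\Q)\cong S_3$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $Z=x^{2\kappa+1}$ and $b=\prod_{i=0}^Ju_i^2\prod_{\ell\in\Sigma}\ell^2$, so that $b\leq Z$. We choose the $t_j$ one after another. Take $1\leq a\leq b$ such that
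\begin{itemize}
\item $f(a)$ has valuation $1$ at the primes of $\Sigma\cup\{u_j\}$, and $a$ reduces modulo $\ell\in\Sigma$ to a root with Tate line $L_\ell$;
\item $a\equiv t_0\bmod u_0$, and $u_i\nmid f(a)$ for $i\neq j$.
\end{itemize}
Every $t=a+bz$ satisfies (1). It satisfies (3) as well, since inertia at $u_j$ gives a transposition and Frobenius at $u_0$ gives an element of order $3$.

A prime outside $\cB$ which does not divide $b$ divides $f(a+bz)$ for at most $12$ residue classes of $z$, which is less than half of all classes. By the fundamental lemma of sieve theory \cite[Theorem 2.5]{HR} there is an absolute constant $s$ such that, for $\gg Z/(\log Z)^{12}$ integers $1\leq z\leq Z$, no such prime below $Z^{1/s}$ divides $f(a+bz)$. As $|f(a+bz)|\leq Z^{25}$, at most $R=25s$ such primes divide it. Finally, only $O(Z^{1-1/s})$ values of $z$ make $f(a+bz)$ divisible by a prime of $\cR_1\cup\dots\cup\cR_{j-1}$, so we can avoid them.
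\end{proof}

\section{Quadratic twists}\label{twists}

We now prove Theorem~\ref{MainThm}. In this section $K$ denotes a Galois extension of $\Q$ and $\Delta_K$ the absolute value of its discriminant. For a character $\psi$ of $\Gal(K/\Q)$ we put $\psi(q)=\psi(\Frob_q)$ if the prime $q$ is unramified in $K$, and $\psi(q)=0$ otherwise.

\begin{Thm}[{Lemke Oliver and Smith, \cite[Theorem 1.9]{LS}}]\label{LOS}
Given $D\geq2$ and $\epsilon>0$, there are $B\geq1$ and $\gamma>0$ with the following property. Call a field $K$ with $1<[K:\Q]\leq D$ \emph{bad} if
\[ \Big|\sum_{q\leq H}\psi(q)\Big|\geq H\exp(-\gamma\sqrt{\log H}) \]
for some faithful irreducible character $\psi$ and some $H\geq\max(3,(\log\Delta_K)^B)$. Then the number of bad fields with $\Delta_K\leq\Delta$ is $O(\Delta^\epsilon)$.
\end{Thm}

The $2$-Selmer ranks will be dominated by the following Markov chain on $\Z_{\geq0}$. Let $V=\F_2^2$. In state $s$, put $a=\min(s,2)$ and choose $(v_1,\dots,v_a,\sigma)$ uniformly in $V^a\rtimes\GL(V)$. Let $h=\dim V/(\sigma-1)V$, let $e$ be the dimension of the span of the $v_i$ in this quotient, and move to $s+h-2e$. The probabilities of the increments, multiplied by $96$, are
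\[ \begin{array}{c|ccccc}
 & -2&-1&0&1&2\\ \hline
s=0&0&0&32&48&16\\
s=1&0&24&44&24&4\\
s\geq2&6&36&41&12&1
\end{array} \]

\begin{Lem}\label{LemChain}
Let $g_r(s)$ be the probability that the chain started at $s$ is at $0$ after $r$ steps. Then $g_r$ is non-increasing in $s$. There is a constant $\pi_0>0$ such that $g_r(s)\to\pi_0$ when $r\to\infty$ and $s/r\to0$.
\end{Lem}

\begin{proof}
The table shows that the state following $s+1$ stochastically dominates the state following $s$. The first claim follows by induction on $r$. The chain is irreducible and aperiodic, and for $s\geq2$ the mean increment is $-34/96$. So it is positive recurrent; let $\pi_0$ be the stationary mass at $0$. By the law of large numbers the chain reaches $\{0,1\}$ within $r/2$ steps with probability tending to $1$. Now apply the convergence theorem for Markov chains to the starting points $0$ and $1$.
\end{proof}

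\begin{Not}\label{NotPar}
Given $k$, we fix constants in the following order. Put
\[ \kappa=k+3(\#\cB+R+1),\qquad D_1=960\cdot25^\kappa,\qquad c=(2D_1)^{-\kappa}. \]
Choose $J$ such that
\begin{equation}\label{eqJ}
(\kappa+1)(1-2^{-R-1}\pi_0)^J<c/2,
\end{equation}
and choose $u_1,\dots,u_J$ as in Lemma~\ref{LemCurves}. Put $A=25J(2\kappa+1)$ and $D=\max(D_1,2(96\cdot2^R)^J)$. Apply Theorem~\ref{LOS} with $\epsilon=1/(10D)$, and put $\delta=1/(2B)$. Implied constants may depend on all these data. Finally let $x\to\infty$, put
\[ y=\exp(x^\delta),\qquad r=\lceil(\log x)^2\rceil, \]
and let $\cQ$ be the set of primes in $(\sqrt y,y]$. These primes exceed any fixed power of $x$, so the curves of Lemma~\ref{LemCurves} have good reduction at them.
\end{Not}

\begin{Def}
A field $K$ is \emph{admissible} if $[K:\Q]\leq D$ and the product of its ramified primes outside $\cB\cup\cQ$ is at most $x^A$. Its \emph{support} is the set of its ramified primes in $\cQ$. A subset of $\cQ$ is \emph{clean} if none of its non-empty subsets is the support of a bad admissible field.
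\end{Def}

An admissible field with empty support has $\Delta_K\leq x^{O(1)}$. If the support has $a\geq1$ elements, then $\Delta_K\leq y^{2aD}$. By Theorem~\ref{LOS}, at most $y^{a/4}$ sets of size $a$ are supports of bad admissible fields.

\begin{Lem}\label{LemCheb}
Let $K$ be admissible, with clean support of size at most $r$. Let $\psi$ be a non-trivial irreducible character of $\Gal(K/\Q)$. Then
\[ \sum_{q\in\cQ}\psi(q)\ll y\exp(-x^{\delta/3}). \]
If $\psi$ is ramified at a prime of $\cQ$, then also $\sum_{\ell\leq x}\psi(\ell)=o(x/\log x)$.
\end{Lem}

\begin{proof}
We may replace $K$ by the fixed field of $\ker\psi$; this changes $O(r)$ terms. If the support is now non-empty, then $K$ is not bad. Moreover $(\log\Delta_K)^B\leq(2rDx^\delta)^B\leq x$. Taking $H=x$ and $H=y$ in the definition of a bad field gives both bounds.

If the support is empty, then $\log\Delta_K\ll\log x$. The effective Chebotarev theorem \cite[Theorem 1.3]{LO} bounds the first sum by $O(y^\beta+y\exp(-\gamma'\sqrt{\log y}))$, where $\gamma'>0$ is a constant and $\beta$ is the possible exceptional zero of $\zeta_K$. By \cite[Theorem 3]{St} this zero comes from a quadratic subfield, so Siegel's theorem gives $1-\beta\gg x^{-\delta/2}$.
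\end{proof}

We choose primes $q_1,\dots,q_r$ by a random process. Suppose that $q_1,\dots,q_i$ have been chosen. If they do not form a clean set, the process \emph{fails}. Otherwise, if $i<r$, let $\cQ_i$ be the set of primes in $\cQ$ which split completely in
\[ U_i=\Q(\sqrt{-1},\ \sqrt\ell\ (\ell\in\cB),\ \sqrt{q_1},\dots,\sqrt{q_i}), \]
and choose $q_{i+1}$ uniformly in $\cQ_i$. By quadratic reciprocity $q_{i+1}$ is a local square at $\infty$, at the primes of $\cB$ and at $q_1,\dots,q_i$. Put $d_i=q_1\cdots q_i$ and $d=d_r$. We say that the process \emph{succeeds} if it reaches a clean set $\{q_1,\dots,q_r\}$.

\begin{Lem}\label{LemProcess}
Suppose that $\{q_1,\dots,q_i\}$ is clean and $i<r$. Then $\#\cQ_i\geq y^{3/4}$. Let $K$ be admissible of degree at most $D/2$, with support in $\{q_1,\dots,q_i\}$ and $K\cap U_i=\Q$. Then $\Frob_{q_{i+1}}$ lies in a given conjugacy class $C\subset\Gal(K/\Q)$ with probability $\#C/[K:\Q]+O(1/x)$.

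The process succeeds with probability $1-o(1)$.
\end{Lem}

\begin{proof}
Expand the two conditions on $q\in\cQ$ in products $\psi\eta$, with $\psi$ an irreducible character of $\Gal(K/\Q)$ and $\eta$ a character of $\Gal(U_i/\Q)$. Each $\psi\eta$ is an irreducible character of an admissible field with support in $\{q_1,\dots,q_i\}$, and it is trivial only if $\psi$ and $\eta$ are. By Lemma~\ref{LemCheb} the number of $q\in\cQ_i$ with Frobenius in $C$ is
\[ \frac{\#C\cdot\#\cQ}{[K:\Q][U_i:\Q]}+O\big(y\exp(-x^{\delta/3})\big). \]
Since $[U_i:\Q]=\exp(O((\log x)^2))$, the first two claims follow.

It follows that a given set of $a$ primes occurs among the chosen ones with probability at most $(ry^{-3/4})^a$. So the process fails with probability at most $\sum_{a\geq1}y^{a/4}(ry^{-3/4})^a=o(1)$.
\end{proof}

We first fix $d$ and vary the primes in $\cP$. Let $\Sigma\subset\cP$ be a set of primes modulo which $d$ is a square. Consider the Selmer structure on $E_0^d[5]$ given by $\Lambda_{L_\ell}$ at $\ell\in\Sigma$, and by the Kummer image of $E_0^d$ elsewhere. Denote its Selmer group by $S(d,\Sigma)$. We call $\Sigma$ \emph{large for $d$} if this group is defined and has dimension at least $\kappa$.

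\begin{Prop}\label{PropFive}
Suppose that the process succeeds. If $x$ is large enough, then for a proportion at least $c$ of the tuples $(\ell_1,\dots,\ell_\kappa)\in\cP^\kappa$, one of the sets $\{\ell_1,\dots,\ell_i\}$ with $0\leq i\leq\kappa$ is large for $d$.
\end{Prop}

\begin{proof}
Suppose that $\#\Sigma<\kappa$ and that $S(d,\Sigma)$ is defined and has dimension $s<\kappa$. Its classes restrict to homomorphisms over $F(\sqrt d)$; let $K$ be the extension of $F(\sqrt d)$ which they cut out. It is Galois over $\Q$, of degree at most $D_1$, and unramified outside $\cB\cup\Sigma\cup\{q_1,\dots,q_r\}$. So it is admissible, with clean support.

Let $\tau$ be an element of an inertia group at $q_1$ which moves $\sqrt d$. It fixes $F$ and acts as $-1$ on $E_0^d[5]$. The group $\Gal(K/F(\sqrt d))$ embeds equivariantly in $E_0^d[5]^s$, so $\tau g\tau^{-1}g^{-1}=g^{-2}$ for each of its elements $g$. Hence the normal closure of $\tau$ is $\Gal(K/F)$. An irreducible character of $\Gal(K/\Q)$ is therefore either ramified at $q_1$ or a character of $\Gal(F/\Q)$. We apply Lemma~\ref{LemCheb} to the former, and the ordinary Chebotarev theorem for the fixed field $F$ to the latter. This shows that $(1+o(1))x/([K:\Q]\log x)$ primes up to $x$ split completely in $K$. At least $\#\cP/(2D_1)$ of them lie in $\cP\setminus\Sigma$.

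Let $\ell$ be one of these primes. Then $d$ is a square modulo $\ell$, and every class of $S(d,\Sigma)$ vanishes at $\ell$. So $S(d,\Sigma)\subset S(d,\Sigma\cup\{\ell\})$. By (\ref{lines}) and Lemma~\ref{LemChange}(1) with $h=1$, the larger group has dimension $s+1$. Starting from $\Sigma=\emptyset$, we reach a large set in at most $\kappa$ such steps. The remaining entries of the tuple are arbitrary.
\end{proof}

Next we fix the primes in $\cP$ and vary $d$. For every $\Sigma\subset\cP$ with $\#\Sigma\leq\kappa$, fix curves $E_1,\dots,E_J$ as in Lemma~\ref{LemCurves}. They do not depend on $d$.

\begin{Prop}\label{PropTwo}
Uniformly in $\Sigma$, the probability that the process succeeds and $S^2(E_j^d/\Q)\neq0$ for all $j$ is at most $(1-2^{-R-1}\pi_0)^J+o(1)$.
\end{Prop}

\begin{proof}
Identify the $2$-torsion of all twists of $E_j$ with $V_j=E_j[2]$. Let $\cL^{i,j}$ be the Selmer structure on $V_j$ given by the Kummer image of $E_j$ at the primes of $\cR_j$, and by that of $E_j^{d_i}$ at all other places. Put $s_{i,j}=\dim S(\cL^{i,j})$. Then
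\begin{equation}\label{eqWin}
S^2(E_j^d/\Q)=0 \quad\mbox{if $s_{r,j}=0$ and $d$ is a square modulo every prime of $\cR_j$.}
\end{equation}
The usual $2$-descent bounds $s_{0,j}$ linearly in the number of bad primes and the $2$-rank of the class group of the cubic subfield of $\Q(V_j)$. That field has discriminant, and hence class number, at most $x^{O(1)}$. So $s_{0,j}\ll\log x$, which is $o(r)$.

Suppose that $\{q_1,\dots,q_i\}$ is clean, with $i<r$, and put $q=q_{i+1}$. We compare $\cL^{i,j}$ with $\cL^{i+1,j}$. At $\infty$, at $\cB$ and at $q_1,\dots,q_i$ the number $q$ is a local square. At any other prime outside $\cR_j\cup\{q\}$ the twist by $q$ is unramified, and $E_j^{d_i}$ has either good reduction, or multiplicative reduction with discriminant of odd valuation. In all these cases the Kummer image does not change \cite[Lemma 2.10]{MR2}. At $q$ the old condition is $H^1_{ur}\cong V_j/(\Frob_q-1)V_j$, and the new one meets it trivially \cite[Lemma 2.11]{MR2}.

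Choose $a_j=\min(s_{i,j},2)$ independent classes in $S(\cL^{i,j})$. Representing cocycles, together with the action on $V_j$, define a homomorphism
\[ \Gal(\overline{\Q}/\Q)\to G_j:=V_j^{a_j}\rtimes\GL(V_j). \]
It is surjective, because $\Gal(\Q(V_j)/\Q)=\GL(V_j)$, the module $V_j$ is absolutely irreducible, and $H^1(\GL(V_j),V_j)=0$. Let $K_j$ be the fixed field of its kernel. Let $h_j$ and $e_j$ be the numbers attached to $\Frob_q\in G_j$ in the definition of the Markov chain. The localizations of our classes at $q$ span a space of dimension $e_j$, so Lemma~\ref{LemChange}(2) gives
\begin{equation}\label{eqStep}
s_{i+1,j}\leq s_{i,j}+h_j-2e_j.
\end{equation}

Let $K$ be the compositum of the $K_j$ and of the fields $\Q(\sqrt\ell)$ with $\ell\in\bigcup_j\cR_j$. It is admissible of degree at most $D/2$, with support in $\{q_1,\dots,q_i\}$. Among these fields and $U_i$, only $K_j$ is ramified at $u_j$. The inertia group at $u_j$ contains an element which maps to a transposition in $\GL(V_j)$. Such an element generates $G_j$ as a normal subgroup: its normal closure maps onto $\GL(V_j)$, and commutators with an element of order $3$ give all of $V_j^{a_j}$. Since the $\cR_j$ are disjoint, we conclude that
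\[ \Gal(KU_i/\Q)=\prod_j\big(G_j\times\{\pm1\}^{\cR_j}\big)\times\Gal(U_i/\Q). \]
Now apply Lemma~\ref{LemProcess}. Up to an error $O(1/x)$ in the joint distribution, the right hand sides of (\ref{eqStep}) are $J$ independent steps of the Markov chain, and the symbols $(q/\ell)=(\ell/q)$ with $\ell\in\bigcup_j\cR_j$ are uniform signs, independent of these steps and of each other.

For $i<r$ put
\[ \Phi_i=\prod_{j=1}^J\big(1-2^{-R}g_{r-i}(s_{i,j})\big) \]
if the process reaches a clean set $\{q_1,\dots,q_i\}$, and $\Phi_i=0$ otherwise. Let $\Phi_r$ be the indicator function of the event in the proposition. We claim that the expectations satisfy $\mathbf{E}\Phi_{i+1}\leq\mathbf{E}\Phi_i+O(1/x)$. For $i<r-1$ this follows from (\ref{eqStep}) and the monotonicity in Lemma~\ref{LemChain}. In the last step we use (\ref{eqWin}). For each $j$ independently, the chain moves to $0$ with probability $g_1(s_{r-1,j})$, and the signs make $d$ a square at all primes of $\cR_j$ with probability at least $2^{-R}$. This proves the claim.

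Hence $\mathbf{E}\Phi_r\leq\Phi_0+O(r/x)$. By Lemma~\ref{LemChain} we have $g_r(s_{0,j})\geq\pi_0/2$ for large $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Run the process, and independently choose $(\ell_1,\dots,\ell_\kappa)$ uniformly in $\cP^\kappa$. Consider the $\kappa+1$ sets $\{\ell_1,\dots,\ell_i\}$. By Lemma~\ref{LemProcess} and Proposition~\ref{PropFive}, with probability at least $c-o(1)$ the process succeeds and one of these sets is large for $d$. By Proposition~\ref{PropTwo} and (\ref{eqJ}), with probability at most $c/2+o(1)$ the process succeeds and one of these sets has $S^2(E_j^d/\Q)\neq0$ for all $j$. So for large $x$ there are $d$, $\Sigma$ and $j$ such that $\Sigma$ is large for $d$, and the curve $E=E_j^d$ attached to $\Sigma$ has trivial $2$-Selmer group.

Then $E(\Q)$ is finite and $E[5]\cong E_0^d[5]$. Lemma~\ref{LemRam} at $q_1$ gives $E(\Q)[5]=0$, so $\sha(E/\Q)[5]\cong S^5(E/\Q)$.

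The local conditions of $S^5(E/\Q)$ and $S(d,\Sigma)$ agree outside $\cB\cup\cR_j\cup\{u_j\}$. At the primes of $\Sigma$ this follows from Lemma~\ref{LemTate}, at the divisors of $d$ from Lemma~\ref{LemRam}, and at the other primes from good reduction. At each prime of $\cB\cup\cR_j\cup\{u_j\}$ the Kummer image of $E_0^d$ has dimension at most $3$. The classes in $S(d,\Sigma)$ which vanish at these primes belong to $S^5(E/\Q)$. Therefore
\[ \dim_{\F_5}\sha(E/\Q)[5]\geq\kappa-3(\#\cB+R+1)=k. \]
The $j$-invariant of $E$ is not integral at $u_j$. As the primes $u_1,\dots,u_J$ can be taken arbitrarily large, we obtain infinitely many $j$-invariants.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{MainCor}]
Take $E_0$ with surjective mod $5$ representation. The field $\Q(\sqrt d)$ in the above proof is not contained in $F$, so the representation on $E[5]\cong E_0^d[5]$ is surjective too. In particular $E$ has no rational $5$-isogeny. By Lemma~\ref{LemIsog}, isogenies of other prime degrees occur for only finitely many of the $j$-invariants.
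\end{proof}

\end{document}
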